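\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theoremalph}{Theorem}
\newtheorem{Coro}[theoremalph]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}[Theorem]{Claim}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ud}{\operatorname{d}}
\newcommand{\PH}{\operatorname{PH}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\e}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
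\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\link}{\rightsquigarrow}

\begin{document}

\title{A $C^r$ connecting lemma for conservative partially hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The connecting lemma is a basic tool of $C^1$ dynamics, and little is known about it in higher regularity. We consider volume-preserving and symplectic partially hyperbolic diffeomorphisms of class $C^r$, $2\le r\le\infty$, with no assumption on the center bundle. We prove that the strong unstable and strong stable manifolds of any two periodic orbits can be connected by a $C^r$-small perturbation. For a $C^r$-generic such diffeomorphism, every homoclinic class is the whole manifold, and periodic measures are dense among all invariant measures. The main step is to show that a random perturbation spreads every strong unstable disc in logarithmic time.
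\end{abstract}

\tableofcontents

\section{Introduction}

Poincar\'e expected that homoclinic orbits abound in a typical conservative system. In the $C^1$-topology this is now understood. Takens \cite{Ta} and Xia \cite{X} proved that hyperbolic periodic points generically have transverse homoclinic points. Hayashi's connecting lemma \cite{Ha} and its extension to pseudo-orbits \cite{BC,ArBC} make it possible to join the invariant manifolds of two periodic orbits, and show that for a generic conservative diffeomorphism the manifold is a single homoclinic class. On the side of measures, Ma\~n\'e's ergodic closing lemma \cite{Ma} led to the following result of \cite{ABC}: on an isolated transitive set of a $C^1$-generic diffeomorphism, periodic measures are dense among invariant measures. Sigmund \cite{Si} had proved this for hyperbolic basic sets.

These perturbation lemmas depend on the scale invariance of the $C^1$-norm. A $C^r$-small perturbation supported in a ball of radius $s$ moves points by less than $s^r$. It can therefore repair a jump of a pseudo-orbit only when the rest of the pseudo-orbit stays comparatively far from the jump. For $r\ge2$, the generic existence of homoclinic points is known on surfaces, by topological arguments \cite{Pi,O,LS}. In higher dimension it is an old open problem.

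One may first ask what happens in the open class of partially hyperbolic diffeomorphisms. Gan and Shi \cite{GS} proved the $C^r$ closing lemma when the center is one-dimensional. They asked \cite[Problem 2]{GS} whether the $C^r$ connecting lemma and the $C^r$ ergodic closing lemma also hold in that case. Shi and Wang \cite{SW} connected neighborhoods of points joined by pseudo-orbits, for dynamically coherent systems with an oriented one-dimensional center. Both works push orbits monotonically along the center, and this has no counterpart in higher dimension. For a two-dimensional center, Xia and H. Zhang \cite{XZ} obtained dense periodic points, and P. Zhang \cite{Zh} obtained homoclinic points, for generic symplectic maps close to products. They use the surface dynamics on compact center leaves. Recently, Crovisier and Potrie \cite{CP} proved that, in a $C^1$-open and dense set of volume-preserving systems with one-dimensional center, either the system is Anosov or both strong foliations are minimal. We know of no $C^r$ connecting lemma for a general center.

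A related construction appears in the work of J. Zhang \cite{Z} on the entropy of mostly expanding diffeomorphisms with one-dimensional center and minimal strong stable foliation. In order to approximate a non-hyperbolic measure, he follows an orbit segment, leaves it inside a strong unstable disc, and comes back along a strong stable manifold. In between, a large deviation estimate on the disc \cite{CYZ} selects an orbit along which a very small piece regains a definite size, in a time proportional to the logarithm of its smallness. A statistical property of unstable discs thus does the work usually given to blenders. In this paper we study the connecting problem in the conservative setting, where we need none of his three hypotheses.

\subsection{Statements of the main results}

Let $M$ be a closed connected manifold of dimension $d$. It carries either a smooth volume $m$, or a symplectic form with associated volume $m$, and $m(M)=1$. A diffeomorphism is \emph{conservative} if it preserves the given structure. It is \emph{partially hyperbolic} if there is an invariant dominated splitting $TM=E^s\oplus E^c\oplus E^u$ in which $E^s$ is uniformly contracted, $E^u$ is uniformly expanded, and both are non-zero. The bundles $E^s$ and $E^u$ are tangent to the strong stable and strong unstable foliations $\cF^s$ and $\cF^u$.

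We fix $r\in\{2,3,\dots,\infty\}$, and let $\PH^r$ be the space of conservative partially hyperbolic $C^r$ diffeomorphisms, with the $C^r$-topology. It is a Baire space. The orbit of a periodic point $p$ is denoted by $\cO_p$.

\begin{theoremalph}\label{thm.connecting}
Let $f\in\PH^r$, let $p,q$ be periodic points of $f$, possibly equal, and let $U\subset M$ be a non-empty open set. Then every neighborhood of $f$ in $\PH^r$ contains a diffeomorphism $g$ such that
\begin{itemize}
\item[--] $g=f$ near $\cO_p\cup\cO_q$;
\item[--] both $\cF^u_g(\cO_p)\cap\cF^s_g(\cO_q)$ and $\cF^u_g(\cO_q)\cap\cF^s_g(\cO_p)$ meet $U$.
\end{itemize}
\end{theoremalph}

\begin{Remark}
The center may have any dimension. We assume no dynamical coherence, bunching or accessibility, and $p,q$ need not be hyperbolic. If $p,q$ are hyperbolic with different indices, then $g$ has a heterodimensional cycle. So heterodimensional cycles are $C^r$-dense among the elements of $\PH^r$ that have saddles of different indices.
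\end{Remark}

As a consequence, we get the $C^r$ version of the theorem of Bonatti and Crovisier for these systems.

\begin{Coro}\label{cor.homoclinic}
There is a residual subset of $\PH^r$ whose elements have the following property. If $p,q$ are hyperbolic periodic points with $\dim W^u(p)+\dim W^s(q)\ge d$, then the transverse intersections of $W^u(\cO_p)$ and $W^s(\cO_q)$ are dense in $M$. In particular,
\begin{itemize}
\item[--] the homoclinic class of every hyperbolic periodic point is $M$;
\item[--] any two hyperbolic periodic orbits of the same index are homoclinically related.
\end{itemize}
\end{Coro}

The same construction joins arbitrary orbit segments into a periodic orbit. This gives a generic form of the ergodic closing lemma, which covers measures of zero entropy and non-ergodic measures. A \emph{periodic measure} is the invariant probability on a periodic orbit.

\begin{theoremalph}\label{thm.measures}
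For $f$ in a residual subset of $\PH^r$, every $f$-invariant probability measure is a weak$*$ limit of periodic measures of $f$.
\end{theoremalph}

\begin{Coro}\label{cor.poulsen}
For $f$ in a residual subset of $\PH^r$, the invariant probability measures form a Poulsen simplex. The set of ergodic measures is path connected, and a generic invariant measure is ergodic and has full support.
\end{Coro}

\begin{Remark}
Let us be precise about the scope of these results. We treat conservative systems only, whereas \cite[Problem 2]{GS} also concerns dissipative ones. Theorem~\ref{thm.connecting} connects the invariant manifolds of periodic orbits, not arbitrary half-orbits, and its perturbation is not local. Theorem~\ref{thm.measures} is a statement about generic $f$, and we do not prove Ma\~n\'e's lemma for every $f$.
\end{Remark}

To approximate measures, we follow \cite{Z} in leaving an orbit segment inside a strong unstable disc and coming back along a strong stable manifold. Since the center need not expand, a disc cannot be expected to regain a definite size. We ask instead that it spread over a set of not too small volume. This is achieved by a random perturbation, together with a large deviation estimate on unstable discs. Random perturbations were used to spread unstable curves by Tsujii \cite{Ts}, and the usefulness of an orbit point far from all the others is familiar from \cite{KH}. The role of minimality is played by the connectedness of $M$ and the invariance of the volume, in an argument that recalls Brin's proof of transitivity \cite{Br}.

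\section{Preliminaries}

This section gathers standard facts on strong foliations and on local perturbations. We write $B(E,t)$ for the closed $t$-neighborhood of a set or a point $E$. The letter $C$ denotes constants that may change from line to line. Each statement on unstable plaques has a stable counterpart, obtained by reversing time.

\subsection{Plaques of the strong foliations}

Fix $f\in\PH^r$ and an adapted metric \cite{Go}. Take smooth bundles $F$ and $F'$ close to $E^u$ and $E^s\oplus E^c$, a small $r_0>0$, and a small $C^2$-neighborhood $\cU$ of $f$ among conservative diffeomorphisms. Let $F_z(t)$ be the closed ball of radius $t$ in $F_z$. For $g\in\cU$, the strong unstable leaf of $z$ is parametrized near $z$ by
\[\theta_{g,z}(v)=\exp_z(v+\phi_{g,z}(v)),\qquad v\in F_z(10r_0),\]
where $\phi_{g,z}$ takes values in $F'_z$, vanishes at $0$ and is $\frac1{10}$-Lipschitz.

For $t\le10r_0$, the \emph{plaque} $W^u(z,t)=\theta_{g,z}(F_z(t))$ lies between the balls of radii $t/2$ and $2t$ of the leaf, and its diameter is less than $1$. Let $\lambda^u_{z,t}$ be the image under $\theta_{g,z}$ of the normalized Lebesgue measure of $F_z(t)$. It is uniformly comparable to the normalized leaf volume on the plaque. When $t=r_0$ we write $W^u(z)$ and $\lambda^u_z$. The leaf volume is denoted by $\vol$.

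\begin{Lemma}\label{l.plaques}
There are $\kappa,\alpha\in(0,1)$ and $\Lambda,C_0>1$ such that the following hold for all $g\in\cU$, $z\in M$ and $t\le10r_0$.
\begin{enumerate}
\item The maps $g^{\pm1}$ are $\Lambda$-Lipschitz. The map $g^{-1}$ sends $W^u(z,t)$ into $W^u(g^{-1}z,t)$, and contracts distances on it by the factor $\kappa$.
\item If $g'\in\cU$ equals $g$ on $B(g^{-j}z,3t)$ for $1\le j\le n$, then $\theta_{g,z}$ and $\theta_{g',z}$ are $C_0\kappa^n$-close on $F_z(t)$.
\item For each $z'$ there is a linear isometry $\iota:F_z\to F_{z'}$ such that $\theta_{g,z}$ and $\theta_{g,z'}\circ\iota$ are $C_0\ud(z,z')^\alpha$-close.
\item For every $n\ge0$, the Jacobian of $g^{-n}$ along a plaque varies by a factor at most $C_0$. So does the density of the conditional measure of $m$ on a plaque of a foliation box.
\end{enumerate}
\end{Lemma}

\begin{proof}
Item 1 is part of the strong unstable manifold theorem \cite[Section 5]{HPS}. There, $\phi_{g,z}$ is obtained by applying graph transforms along the backward orbit of $z$. These are uniform contractions for the distance $\sup_v|\phi(v)-\phi'(v)|/|v|$, on graphs over discs of any radius $t\le10r_0$. In item 2, both plaques are images of graphs at $g^{-n}z$ under the same $n$ transforms. For item 3, since $\cU$ is $C^2$-bounded, the last $n$ transforms at $z$ and at $z'$ differ by at most $C\Lambda^n\ud(z,z')$. So the parametrizations differ by at most $C(\kappa^n+\Lambda^n\ud(z,z'))$, and one optimizes over $n$. Item 4 is the classical bounded distortion and absolute continuity of the strong foliations \cite{BP,PS}.
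\end{proof}

\subsection{Volume estimates along plaques}

The next lemma will serve as a Markov property.

\begin{Lemma}\label{l.markov}
Let $g\in\cU$, $t\ge0$ and $\e>0$. Let $A,A'$ be Borel sets such that every $z\in A$ satisfies
\[g^{-t}\big(W^u(g^tz)\big)\subset A'\quad\text{and}\quad\lambda^u_{g^tz}(g^tA)\le\e.\]
Then $m(A)\le C\e\,m(A')$. If $A$ and $A'$ lie in one strong unstable leaf, then also $\vol(A)\le C\e\vol(A')$. The constant $C$ depends only on $\cU$.
\end{Lemma}

\begin{proof}
For the second assertion, take a maximal $r_0/2$-separated subset $\{z_i\}$ of $g^tA$, for the leaf distance. The plaques $W^u(z_i)$ cover $g^tA$ with bounded overlap. By bounded distortion, $A$ occupies a proportion at most $C\e$ of each set $g^{-t}W^u(z_i)\subset A'$. Sum over $i$.

For the first assertion we may assume $t=0$, since $m$ is invariant. Cover $M$ by a bounded number of foliation boxes made of plaques of radius $r_0/10$. If such a plaque contains a point $z\in A$, then it lies in $W^u(z)\subset A'$, and the conditional measure of $A$ on it is at most $C\e$. Integrate over the plaques and sum over the boxes.
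\end{proof}

\begin{Corollary}\label{c.balls}
For $g\in\cU$, $z,x\in M$, $s>0$, and integers $t\ge0$ and $j<t$,
\[\lambda^u_z\{b:\ \ud(g^tb,x)\le s\}\le Cs\quad\text{and}\quad\lambda^u_z\{b:\ \ud(g^tb,g^jb)\le s\}\le Cs.\]
\end{Corollary}

\begin{proof}
Let $t=0$. Two points $b,b'\in W^u(z)$ of the second set satisfy $\ud(b,b')\le2s+\kappa\ud(b,b')$. So both sets meet the plaque in a set of diameter at most $Cs$, which gives the bounds. For $t>0$, apply Lemma~\ref{l.markov}, taking for $A'$ the ball of radius $4r_0$ around $z$ in its leaf.
\end{proof}

\subsection{Local conservative perturbations}

By the theorems of Moser and Darboux, $M$ has a finite atlas in which the volume, or the symplectic form, is standard. Translations are taken in these charts.

\begin{Lemma}\label{l.translation}
Let $k\ge2$. For $t>0$ small and $c\in M$, there is a continuous family of smooth conservative diffeomorphisms $h_w$, indexed by $w\in\RR^d$ with $|w|\le t^{k+1/2}$, such that
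\begin{itemize}
\item $h_w$ is supported in $B(c,3t)$, and $h_w(x)=x+w$ on $B(c,2t)$;
\item $h_0=\id$ and $h_w^{-1}=h_{-w}$;
\item $h_w$ moves points by at most $C|w|$, and $\|h_w-\id\|_{C^k}\le C|w|t^{-k}$.
\end{itemize}
\end{Lemma}

\begin{proof}
The constant vector field $w$ has a linear potential vanishing at $c$. It is a Hamiltonian function in the symplectic case, and a primitive of the $(d-1)$-form dual to $w$ in the volume case. Multiply it by a cut-off function equal to $1$ on $B(c,\frac52t)$, supported in $B(c,3t)$, and with $j$-th derivatives $O(t^{-j})$. The resulting conservative vector field has $C^j$-norm $O(|w|t^{-j})$. Take its time-one map.
\end{proof}

A periodic orbit is \emph{non-degenerate} if $1$ is not an eigenvalue of the derivative at the period. Such an orbit persists under perturbation.

\begin{Lemma}\label{l.derivative}
By an arbitrarily $C^r$-small conservative perturbation that keeps the orbits concerned, one can
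\begin{itemize}
\item make a given periodic orbit non-degenerate;
\item make a given non-periodic intersection of $W^u(\cO_p)$ and $W^s(\cO_q)$ transverse, if $p,q$ are hyperbolic and $\dim W^u(p)+\dim W^s(q)\ge d$.
\end{itemize}
\end{Lemma}

\begin{proof}
Take a point $z$ of the orbit, and a ball around $z$ that misses the rest of the closure of the orbit. Let $G$ be $SL(d,\RR)$ or the symplectic group. Cutting off the potential of a linear vector field gives a perturbation in this ball that fixes $z$ and multiplies the derivative at $z$ by any prescribed element of $G$ close to the identity. In both cases, the bad elements form a proper analytic subset of the connected group $G$. For the second item in the symplectic case, recall that the two tangent spaces are Lagrangian.
\end{proof}

\section{Existence of orbits with a prescribed itinerary}

All our results will be deduced from the following specification property, which holds after a perturbation.

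\begin{Theorem}\label{thm.key}
Let $f\in\PH^r$, let $\cV$ be a neighborhood of $f$, and let $P$ be a finite invariant set, possibly empty. Let $N\ge1$ and $\beta\in(0,1/2)$. Then there are $g\in\cV$ and an integer $n>1/\beta$ with the following properties.
\begin{enumerate}
\item For any $x_1,\dots,x_N\in M$, some $\tilde g\in\cV$ has a periodic orbit made of $N$ consecutive pieces, with lengths between $n$ and $(1+\beta)n$. The first point $y_i$ of the $i$-th piece satisfies
\[\ud(\tilde g^jy_i,g^jx_i)<\beta\quad\text{for }\beta n\le j\le(1-\beta)n.\]
\item For any $p,q\in P$ and $x\in M$, there is $\tilde g\in\cV$, equal to $f$ near $P$, such that both $\cF^u_{\tilde g}(\cO_p)\cap\cF^s_{\tilde g}(\cO_q)$ and $\cF^u_{\tilde g}(\cO_q)\cap\cF^s_{\tilde g}(\cO_p)$ meet $B(x,\beta)$.
\end{enumerate}
\end{Theorem}

Here is the idea. A first perturbation, of wavelength $\rho$, makes the iterates of every plaque spread, with density at most $D$ at a very small scale. The bound $D$ is a power of $1/\rho$ that does not depend on this scale. When the forward image of an unstable plaque overlaps the backward image of a stable plaque, one can jump from the first to the second at many different places. We show that any two plaques are joined by a short chain of such overlaps and true orbit segments. We then choose each jump far from the rest of the pseudo-orbit, and repair all the jumps by a second perturbation.

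We now fix $f,\cV,P,N,\beta$. We also fix a finite $k$ with $2\le k\le r$, such that $f\circ h\in\cV\cap\cU$ for every smooth conservative $h$ that is $C^k$-close enough to the identity. All statements below are meant for $\rho>0$ small enough, and no constant depends on $\rho$. Put
\[\ell=\log(1/\rho),\qquad D=\rho^{-(k+3)d}.\]
A \emph{scale} is a number $\rho^\gamma$, and a \emph{time} is an integer $\lceil R\ell\rceil$, where $\gamma,R\ge1$ are constants.

\subsection{Spreading the plaques by a random perturbation}

\begin{Definition}
A map $g\in\cU$ is \emph{$(\sigma,T)$-spreading} if, for every $z\in M$ and every Borel set $E$,
\[\lambda^u_z(g^{-T}E)\le D\,m(B(E,\sigma))\quad\text{and}\quad\lambda^s_z(g^{T}E)\le D\,m(B(E,\sigma)).\]
\end{Definition}

Let $\{c_i\}_{i\in I}$ be a maximal $\rho$-separated subset of $M$, so that $\#I\le C\rho^{-d}$. Let $I_*$ be the set of $i$ with $\ud(c_i,P)\le5\rho$. Put $w_i=0$ for $i\in I_*$. For the other indices, let the $w_i$ be independent and uniformly distributed in the ball of radius $\eta=\rho^{k+1}$ of $\RR^d$. Let $h_{i,w_i}$ be given by Lemma~\ref{l.translation} with $c=c_i$ and $t=\rho$. Compose these maps in a fixed order to get $h_w$, and put
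\[g_w=f\circ h_w.\]
The balls $B(c_i,4\rho)$ have bounded overlap. Hence a point is moved by at most $C\eta$ during the whole composition, and $\|h_w-\id\|_{C^k}\le C\rho$. Moreover, $g_w(x)$ depends on $w_i$ only if $\ud(x,c_i)\le4\rho$. In particular $g_w=f$ near $P$.

\begin{Proposition}\label{p.spreading}
For each scale $\sigma$ there is $R_0$ such that, for every time $T=\lceil R\ell\rceil$ with $R\ge R_0$, the map $g_w$ is $(\sigma,T)$-spreading with probability tending to $1$ as $\rho\to0$.
\end{Proposition}

We call such a time \emph{admissible} for $\sigma$. The proof needs the following large deviation estimate. It says that, on an unstable plaque, very few orbit segments fail to contain an isolated point.

\begin{Lemma}\label{l.deviation}
For each $\gamma\ge1$ there is $R_0$ such that the following holds for every time $T=\lceil R\ell\rceil$ with $R\ge R_0$. Let $g\in\cU$ and $z\in M$, and let $\cZ\subset M$ have at most $\ell^4$ points. Then the set of $b\in W^u(z)$ such that
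\[\ud\big(g^tb,\ \cZ\cup\{g^jb:\ 0\le j<T,\ j\ne t\}\big)\le11\rho\quad\text{for all }0\le t<T\]
has leaf volume at most $\rho^\gamma$.
\end{Lemma}

\begin{proof}
Let $b$ be in this set. Call $t\in[0,T)$ \emph{constrained} if $g^tb$ is within $11\rho$ of $\cZ\cup\{g^jb:0\le j<t\}$. The points $g^tb$ with $t$ unconstrained are $11\rho$-separated. Each of them is within $11\rho$ of a later point $g^jb$, and this $j$ is constrained. A given $j$ serves boundedly many $t$. So there are at least $T/C$ constrained integers.

Put $q=\lceil2\gamma\rceil$ and $n=\lceil\ell/|\log\kappa|\rceil$, so that $\kappa^n\le\rho$. If $R_0$ is large, there are constrained integers $t_1<\dots<t_q$ with gaps at least $n$. There are at most $T^q$ choices for them, and we fix one.

For $0\le l\le q$, let $A_l$ be the set of points $b$ of the leaf, at leaf distance at most $2(q-l+1)r_0$ from $z$, such that
\[\ud\big(g^{t_i}b,\ \cZ\cup\{g^jb:0\le j<t_i\}\big)\le(11+2(q-l))\rho\quad\text{for }1\le i\le l.\]
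Let $l\ge1$, $b\in A_l$ and $b'\in g^{-t_l}W^u(g^{t_l}b)$. Then $b'\in W^u(b)$, and $\ud(g^jb,g^jb')\le\rho$ for $j\le t_l-n$. So $b'\in A_{l-1}$. By Corollary~\ref{c.balls} with $t=0$, the set $g^{t_l}A_l$ has measure at most $C(\ell^4+T)\rho$ on each plaque. Lemma~\ref{l.markov} gives $\vol(A_l)\le C(\ell^4+T)\rho\vol(A_{l-1})$. The total volume is thus at most
\[CT^q\big(C(\ell^4+T)\rho\big)^q\le\rho^{q/2}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.spreading}]
Take $R_0$ from Lemma~\ref{l.deviation}, with $\gamma$ so large that $\rho^{\gamma-d-1}\le\sigma^d$. Choose a time $n_1$ such that $C_0\Lambda^T\kappa^{n_1}\le\sigma/2$. Fix $z\in M$ and a ball $B$ of radius $4\sigma$.

The plaque of $z$ depends on $w$, so we first replace it by a disc that depends on few coordinates. Let
\[I_0=I_*\cup\{i:\ \ud(c_i,g_w^{-j}z)\le10\rho\text{ for some }1\le j\le n_1\}.\]
If $w'$ agrees with $w$ on $I_0$, then $g_{w'}=g_w$ on the balls $B(g_w^{-j}z,3\rho)$, $1\le j\le n_1$, and $w'$ defines the same set $I_0$. Let $\bar w$ equal $w$ on $I_0$ and $0$ elsewhere, and put $\bar\theta=\theta_{g_{\bar w},z}$. By item 2 of Lemma~\ref{l.plaques},
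\begin{equation}\label{e.frozen}
\ud\big(g_w^j\bar\theta(v),\ g_w^j\theta_{g_w,z}(v)\big)\le\sigma/2\le\rho/2\quad\text{for }v\in F_z(\rho),\ 0\le j\le T.
\end{equation}
Let $Y(w)$ be the proportion of $v\in F_z(\rho)$ such that $g_w^T\bar\theta(v)\in B$.

We estimate the moment of $Y$ of order $L=\lceil\ell^2\rceil$. Let $v_1,\dots,v_L$ be uniform in $F_z(\rho)$, independent of each other and of $w$, and put $b_l=\bar\theta(v_l)$. Then $\mathbb E(Y^L)$ is the probability that $g_w^Tb_l\in B$ for all $l$. Define
\[I_l=I_{l-1}\cup\{i:\ \ud(c_i,g_w^jb_l)\le4\rho\text{ for some }0\le j<T\}.\]
One has $\#I_l\le C\ell^3\le\ell^4$. For each $I'\subset I$, the event $\{I_l=I'\}$ depends only on $v_1,\dots,v_l$ and $w|_{I'}$. Let $\mathcal G_l$ be the $\sigma$-algebra generated by $v_1,\dots,v_l$, $I_l$ and $w|_{I_l}$. It determines $\bar\theta$ and the points $g_w^Tb_1,\dots,g_w^Tb_l$. Conditionally on $\mathcal G_l$, the variables $v_{l+1}$ and $w_i$, $i\notin I_l$, are independent and keep their laws.

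\begin{Claim}
With $D_0=\rho^{-(k+2)d-1}$, one has $\mathbb P(g_w^Tb_l\in B\mid\mathcal G_{l-1})\le D_0\sigma^d$.
\end{Claim}

\begin{proof}
Let $\cZ=\{c_i:i\in I_{l-1}\}$. Call $t\in[0,T)$ \emph{isolated} if $g_w^tb_l$ is at distance more than $10\rho$ from $\cZ$ and from every $g_w^jb_l$ with $0\le j<T$, $j\ne t$.

If no $t$ is isolated, then by \eqref{e.frozen} the point $\theta_{g_w,z}(v_l)$ belongs to the set of Lemma~\ref{l.deviation}. For fixed $w$, this has probability at most $C\rho^{-d}\rho^\gamma\le\sigma^d$ with respect to $v_l$.

If $t$ is isolated, choose $i$ with $\ud(g_w^tb_l,c_i)\le\rho$. Then $i\notin I_{l-1}$, and the other points of the segment are at distance more than $9\rho$ from $c_i$. Fix such a pair $(t,i)$, and fix all the variables except $w_i$. Let $w'$ be obtained from $w$ by setting $w_i=0$. Write $h_w=h^+\circ h_{i,w_i}\circ h^-$, where $h^\pm$ do not depend on $w_i$. On the event just described,
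\[g_w^Tb_l=\Phi(b'+w_i),\quad\text{where}\quad b'=h^-(g_{w'}^tb_l),\quad\Phi=g_{w'}^{T-t-1}\circ f\circ h^+.\]
Neither $b'$ nor $\Phi$ depends on $w_i$, and $\Phi$ preserves $m$. So the probability that this event occurs with $g_w^Tb_l\in B$ is at most $Cm(B)\eta^{-d}$.

Summing over $(t,i)$, the probability in the claim is at most
\[\sigma^d+CT\rho^{-d}\eta^{-d}\sigma^d\le D_0\sigma^d.\qedhere\]
\end{proof}

It follows that $\mathbb E(Y^L)\le(D_0\sigma^d)^L$. By Markov's inequality, $Y\le2D_0\sigma^d$ outside an event of probability $2^{-L}$.

Choose a scale $\sigma'$ with $C_0\Lambda^T(\sigma')^\alpha\le\sigma$. Let $z$ range over a $\sigma'$-dense finite set, and the center of $B$ over a $\sigma$-dense finite set, both of cardinality at most a power of $1/\rho$. Since $L\ge\ell^2$, the bound on $Y$ holds for all these pairs with probability tending to $1$. By \eqref{e.frozen} and item 3 of Lemma~\ref{l.plaques}, we then have
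\[\lambda^u_{z,\rho}\big(g_w^{-T}B(x,\sigma)\big)\le2D_0\sigma^d\quad\text{for all }z,x\in M.\]
Covering $W^u(z)$ by plaques of radius $\rho$ with bounded overlap gives the same bound for $\lambda^u_z$, up to a constant. Any set $E$ is covered by $C\sigma^{-d}m(B(E,\sigma))$ balls of radius $\sigma$. Since $D/D_0\to\infty$, this proves the first inequality in the definition of spreading.

Finally, $f^{-1}\circ g_w^{-1}\circ f=f^{-1}\circ h_w^{-1}$ is a random perturbation of $f^{-1}$ of the same form. The same proof applies to it, and conjugating back by $f$ only changes the constants. This gives the second inequality.
\end{proof}

\subsection{Generating transitions between plaques}

We choose the remaining parameters in the following order.
\begin{itemize}
\item Put $\e=D^{-5}$, $\e_1=D^{-3}$ and $s_0=D^{-30}$. Take a time $j_0$ with $\kappa^{j_0}\le s_0/2$, and a scale $s$ with $2\Lambda^{j_0}s\le s_0$. Put $\delta=s^{k+1}$ and $\sigma_1=\e\delta$.
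\item Take a time $T$ admissible for $\sigma_1$, with $2\kappa^T\le\delta$. Take a scale $\delta_1$ with $C_0\Lambda^T\delta_1^\alpha\le\sigma_1$, and a time $n_0\ge2T$ with $\kappa^{n_0}\le\delta_1$.
\item Take a scale $\sigma_2$ with $4\Lambda^{n_0}\sigma_2\le\delta_1$, and a time $T_2$ admissible for $\sigma_2$, with $\kappa^{T_2}\le\rho\sigma_2$. Take a scale $\delta_2$ with $C_0\Lambda^{T_2}\delta_2^\alpha\le\sigma_2$.
\item Take a constant integer $J$ with $D^{-J}\le\rho\,\delta_2^d$. Put $H=2JT_2$ and $H'=n_0+H+T_2$. Note that $H'\le C\ell$.
\end{itemize}
By Proposition~\ref{p.spreading}, we can fix $g=g_w$ which is both $(\sigma_1,T)$-spreading and $(\sigma_2,T_2)$-spreading. This is the map $g$ of Theorem~\ref{thm.key}.

Let $\cQ$ be a finite partition of $M$ into \emph{cells} of diameter at most $\delta$ and volume at least $\delta^d/C$. We require that the union $\partial\cQ$ of their boundaries satisfy $m(B(\partial\cQ,t))\le Ct/\delta$ for $t\le\delta$. A regular subdivision of a smooth triangulation has these properties. Define the probability measures
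\[\mu^u_z=g^T_*\lambda^u_z,\qquad\mu^s_z=g^{-T}_*\lambda^s_z.\]
For any union of cells $X$, and for $*=u,s$, the spreading property gives
\begin{equation}\label{e.density}
\mu^*_z(X)\le CD\,m(X).
\end{equation}
It also gives $\mu^*_z(B(\partial\cQ,\sigma_1))\le CD\e\le\e_1$. By item 3 of Lemma~\ref{l.plaques} and the choice of $\delta_1$, we deduce
\begin{equation}\label{e.oscillation}
|\mu^*_z(X)-\mu^*_{z'}(X)|\le\e_1\quad\text{whenever }\ud(z,z')\le\delta_1.
\end{equation}

Let $G(z)$ be the union of the cells $Q$ with $\mu^u_z(Q)\ge\e\,m(Q)$. Then $\mu^u_z(G(z))\ge1-\e$. By \eqref{e.density}, $m(G(z))\ge1/(CD)$.

\begin{Definition}
We say that $z$ is \emph{linked} to $z'$, and write $z\link z'$, if $\mu^s_{z'}(G(z))\ge\e^2$.
\end{Definition}

\begin{Proposition}\label{p.transition}
For any $y,x\in M$, there are $0\le l<1/\e$, points $u_1,\dots,u_l$, and integers $n_1,\dots,n_l\in[n_0,H']$ such that
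\[y\link u_1,\qquad g^{n_1}u_1\link u_2,\qquad\dots,\qquad g^{n_l}u_l\link x.\]
For $l=0$ this means $y\link x$.
\end{Proposition}

\begin{proof}
We build a list of points, starting with $z_0=y$. Suppose that $z_0,\dots,z_j$ have been chosen, and put $X=G(z_0)\cup\dots\cup G(z_j)$. If there are $i\le j$, a point $u$ with $z_i\link u$, and $n\in[n_0,H']$ such that $m(G(g^nu)\setminus X)\ge\e$, we add $z_{j+1}=g^nu$ to the list. The process stops with at most $1/\e$ points. From now on $X$ is the final union, and
\[\psi(z)=\mu^u_z(X),\qquad\chi(z)=\mu^s_z(X).\]
If $\chi(z)\ge\e$, then $z_i\link z$ for some $i$. It is therefore enough to prove that $\chi\ge\e$ everywhere.

Since the process has stopped, \eqref{e.density} gives
\begin{equation}\label{e.closed}
\chi(z)\ge\e\ \Longrightarrow\ \psi(g^nz)\ge1-\e-CD\e\ge1-\e_1\quad\text{for all }n\in[n_0,H'].
\end{equation}
Next, apply Lemma~\ref{l.markov} and its stable version, with $t=0$ and $A'=M$, to the sets $\{\psi\ge1-2\e_1\}\setminus g^{-T}X$ and $g^TX\cap\{\chi<3\e_1\}$. Both have volume at most $C\e_1$. Hence
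\begin{equation}\label{e.volumes}
m\{\psi\ge1-2\e_1\}\le m(X)+C\e_1,\qquad m\{\chi\ge3\e_1\}\ge m(X)-C\e_1.
\end{equation}
Define
\[\Psi=\{\psi\ge1-\e_1\},\qquad S=g^{n_0}\{\chi\ge2\e_1\},\]
\[K_1=B(\Psi,\sigma_2),\qquad K_2=B(M\setminus S,\sigma_2),\qquad K=K_1\cap K_2.\]
By \eqref{e.oscillation} and the choice of $\sigma_2$,
\begin{equation}\label{e.K12}
\psi\ge1-2\e_1\ \text{ on }B(K_1,2\sigma_2),\qquad\chi\circ g^{-n_0}<3\e_1\ \text{ on }B(K_2,2\sigma_2).
\end{equation}
By \eqref{e.closed}, the set $g^{n_0}\{\chi\ge3\e_1\}$ is contained in $\{\psi\ge1-2\e_1\}$. By \eqref{e.K12}, $B(K,2\sigma_2)$ lies in the difference of these two sets. So \eqref{e.volumes} gives $m(B(K,2\sigma_2))\le C\e_1$. Since $g$ is $(\sigma_2,T_2)$-spreading,
\begin{equation}\label{e.escape}
\lambda^u_z\big(g^{-T_2}B(K,\sigma_2)\big)\le CD\e_1=CD^{-2}\quad\text{for all }z\in M.
\end{equation}

Let $Z=S\cup gS\cup\dots\cup g^HS$. By \eqref{e.closed}, $Z\subset\Psi$. We first show that $Z$ is invariant up to a very small error.

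\begin{Claim}\label{cl.invariant}
One has $m(g^{-T_2}Z\setminus Z)\le T_2D^{-J}$.
\end{Claim}

\begin{proof}
For $0\le l\le J$, put
\[A_l=\{z:\ \ud(g^{2iT_2}z,K)\le(J-l)\rho\sigma_2\text{ for }1\le i\le l\}.\]
Let $l\ge1$, $t=(2l-1)T_2$ and $z\in A_l$. Since $\kappa^{T_2}\le\rho\sigma_2$, the set $g^{-t}W^u(g^tz)$ lies in $A_{l-1}$. Also $g^tA_l\subset g^{-T_2}B(K,\sigma_2)$. By \eqref{e.escape} and Lemma~\ref{l.markov}, $m(A_l)\le D^{-1}m(A_{l-1})$. Hence $m(A_J)\le D^{-J}$.

A point of $gZ\setminus Z$ is of the form $g^{H+1}z$, where $z\in S$ and $g^jz\notin S$ for $1\le j\le H+1$. Then $g^jz\in\Psi\setminus S\subset K$ for $1\le j\le H$, so $z\in A_J$. Thus $m(gZ\setminus Z)\le D^{-J}$. As $m$ is invariant,
\[m(g^{-1}Z\setminus Z)=m(Z\setminus gZ)=m(gZ\setminus Z)\le D^{-J}.\]
The claim follows by summing over $T_2$ iterates.
\end{proof}

\begin{Claim}\label{cl.dichotomy}
For each $z\in M$, the set $g^{T_2}W^u(z)$ is contained in exactly one of $K_1$ and $K_2$.
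\end{Claim}

\begin{proof}
By \eqref{e.escape}, it is not contained in both.

Suppose first that some $b'\in Z$ is within $\delta_2$ of some $b\in W^u(z)$. There is $n\in[n_0,n_0+H]$ with $\chi(g^{-n}b')\ge2\e_1$. Let $c\in W^u(b',10r_0)$. Then $\ud(g^{-n}c,g^{-n}b')\le\kappa^{n_0}\le\delta_1$, so $\chi(g^{-n}c)\ge\e_1\ge\e$ by \eqref{e.oscillation}. Since $n+T_2\le H'$, \eqref{e.closed} gives $g^{T_2}c\in\Psi$. Now $W^u(z)\subset W^u(b,10r_0)$, and the latter plaque lies within $C_0\delta_2^\alpha$ of $W^u(b',10r_0)$. By the choice of $\delta_2$, we get $g^{T_2}W^u(z)\subset K_1$.

Otherwise, for each $b\in W^u(z)$ the ball $B(b,\delta_2)$ is disjoint from $Z$. Its volume is larger than $T_2D^{-J}$. By Claim~\ref{cl.invariant}, it contains a point $b'$ with $g^{T_2}b'\notin Z$, and in particular $g^{T_2}b'\notin S$. So $g^{T_2}b\in K_2$.
\end{proof}

The sets $K_i$ are closed and the plaques vary continuously. So the two sets $\{z:g^{T_2}W^u(z)\subset K_i\}$ are closed, and by Claim~\ref{cl.dichotomy} they form a partition of $M$. As $M$ is connected, one of them is $M$. Therefore $K_1=M$ or $K_2=M$.

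If $K_2=M$, then \eqref{e.K12} and \eqref{e.volumes} give $m(X)\le C\e_1$. This contradicts $m(X)\ge m(G(y))\ge1/(CD)$. So $K_1=M$, and the same two formulas give $m(M\setminus X)\le C\e_1$. By \eqref{e.density}, $\chi\ge1-CD\e_1\ge\e$ everywhere.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.key}}

Let $n=\lceil D^7\rceil$. We denote by $[u,t]$ the orbit segment $u,gu,\dots,g^tu$.

For item 1, consider the segments $[x_i,n]$. Use Proposition~\ref{p.transition} to join the end of each of them to the beginning of the next, in cyclic order. This gives a cyclic chain of segments, in which the end of each segment is linked to the beginning of the next.

For item 2, join in the same way $p$ to the segment $[g^{-n_0}x,2n_0]$, and this segment to $q$. This gives a chain that starts with a link from $p$ and ends with a link to $q$. Take also a second such chain, from $q$ to $p$.

In both cases every segment has length at least $n_0$, and there are at most $D^6$ links. Let $\cP$ be the union of $P$ and of all the segments. It has at most $D^9$ points.

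\medskip\noindent\emph{Choice of the jumps.} A \emph{realization} of a link $z\link z'$ is a pair of points $b\in W^u(z)$, $a\in W^s(z')$ such that $g^Tb$ and $g^{-T}a$ lie in the same cell. Its \emph{jump point} is $g^Tb$, and its \emph{trace} is
\[\{g^jb:\ -T\le j<T\}\cup\{g^ja:\ -T<j\le T\}.\]

\begin{Claim}\label{cl.jumps}
The links can be realized so that each jump point is at distance more than $s_0$ from $\cP$ and from the other jump points, and at distance more than $s$ from all the traces.
\end{Claim}

\begin{proof}
We treat the links one after the other. Let $z\link z'$ be the current one. Call $b\in W^u(z)$ \emph{bad} if one of the following holds:
\begin{enumerate}
\item[(i)] $g^Tb$ is within $s_0$ of $\cP$, of an earlier jump point, or of an earlier trace;
\item[(ii)] $\ud(g^Tb,g^jb)\le2s$ for some $-T\le j<T$;
\item[(iii)] $\ud(g^jb,e)\le s$ for some earlier jump point $e$ and some $-T\le j<T$.
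\end{enumerate}
Call $a\in W^s(z')$ \emph{bad} if it satisfies (ii) or (iii) with $g$ replaced by $g^{-1}$.

These conditions are unions of at most $D^{10}$ elementary conditions, one for each point or index involved. Each has measure at most $Cs_0$. For (i), (ii), and (iii) with $j\ge0$, this is Corollary~\ref{c.balls}. For (iii) with $-j_0<j<0$, the point $b$ lies in a ball of radius $\Lambda^{j_0}s\le s_0$, and the same corollary applies. For $-T\le j\le-j_0$, the point $g^jb$ is within $s_0/2$ of $g^jz\in\cP$. Since $\ud(e,\cP)>s_0\ge2s$, condition (iii) does not occur. The same holds for $a$. So the bad points have measure at most $D^{-19}$ on each of the two plaques.

Consider the cells of $G(z)$ that contain no point $g^Tb$ with $b$ good. Their union has $\mu^u_z$-measure at most $D^{-19}$, and hence volume at most $D^{-19}/\e=D^{-14}$. By \eqref{e.density}, its $\mu^s_{z'}$-measure is at most $CD^{-13}$. But
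\[\mu^s_{z'}(G(z))\ge D^{-10}>CD^{-13}+D^{-19}.\]
So some cell contains $g^Tb$ and $g^{-T}a$ with both $b$ and $a$ good. Since $\ud(g^Tb,g^{-T}a)\le\delta<s$, condition (ii) keeps the new jump point away from its own trace. Conditions (i) and (iii) give the other requirements.
\end{proof}

\noindent\emph{Gluing along the segments.} Let $[u,t]$ be a segment of a chain. The preceding link provides $a\in W^s(u)$, and the following link provides $b\in W^u(g^tu)$. The point $b'=g^{-t}b$ is within $\kappa^t\le\delta_1$ of $u$. By item 3 of Lemma~\ref{l.plaques}, there is $y\in W^s(b')$ with $\ud(y,a)\le C_0\delta_1^\alpha$. For $j\ge0$ we have $\ud(g^jy,g^jb')\le\kappa^j$, and for $j\le t$ we have $\ud(g^jb',g^ju)\le\kappa^{t-j}$. By the choice of the parameters, $g^jy$ is within $\delta$ of
\[g^ja\ \text{ for }|j|\le T,\qquad g^ju\ \text{ for }T\le j\le t-T,\qquad g^{j-t}b\ \text{ for }|j-t|\le T.\]
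We replace $[u,t]$ by the piece of orbit $(g^jy)_{-T\le j\le t+T}$.

In item 2, we also use the half-orbit $(g^jb)_{j\le T}$ for the first link of each chain, and the half-orbit $(g^ja)_{j\ge-T}$ for the last link. Their points with $|j|>T$ are within $\kappa^T\le\delta$ of $P$.

Now consider a link with jump point $e$. The piece before it ends at a point $e^-$, the piece after it starts at a point $e^+$, and $\ud(e^\pm,e)\le2\delta$. Every point of the pieces other than these endpoints is within $\delta$ of $\cP$ or of a trace. By Claim~\ref{cl.jumps}, it lies outside all the balls $B(e,s/2)$. These balls are pairwise disjoint, and they miss $P$.

\medskip\noindent\emph{The second perturbation.} Apply Lemma~\ref{l.translation} at each jump point $e$, with $t=s/10$ and $w=e^+-e^-$. We get a smooth conservative diffeomorphism $h'$, supported in the union of the balls $B(e,s/2)$, such that $h'(e^-)=e^+$ for every link and
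\[\|h'-\id\|_{C^k}\le C\delta s^{-k}=Cs.\]
Thus $\tilde g=g\circ h'=f\circ h_w\circ h'$ belongs to $\cV$, and it equals $f$ near $P$. It agrees with $g$ along the pieces away from their endpoints, and it sends each $e^-$ to $g(e^+)$. So each chain has become a true orbit of $\tilde g$.

In item 1, this orbit is periodic. Let $y_i$ be the point $y$ associated to $[x_i,n]$. The number of iterates from $y_i$ to $y_{i+1}$ lies between $n$ and $n+\e^{-1}(H'+2T)\le n+D^6\le(1+\beta)n$. Moreover $\tilde g^jy_i$ is within $\delta<\beta$ of $g^jx_i$ for $T\le j\le n-T$, and $T\le\beta n$.

In item 2, the orbit of the first chain passes within $\delta$ of $x$. Its distant past lies in the local strong unstable manifold of $\cO_p$ for $g$, and its distant future lies in the local strong stable manifold of $\cO_q$. Near $P$ these manifolds are the same for $g$ and $\tilde g$. The second chain is treated in the same way. This completes the proof of Theorem~\ref{thm.key}.\qed

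\section{Creation of homoclinic and periodic orbits: Proofs of the main results}

We first deduce the connecting lemma and its generic consequence. We then turn to invariant measures.

\begin{proof}[Proof of Theorem~\ref{thm.connecting}]
Take a ball $B(x,\beta)\subset U$, and apply item 2 of Theorem~\ref{thm.key} with $P=\cO_p\cup\cO_q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.homoclinic}]
Fix a countable basis of open sets of $M$. Take three of its elements $B,B',U$ and two integers $n,n'\ge1$. Let $\mathcal A$ be the set of $f\in\PH^r$ such that
\begin{itemize}
\item $f^n$ has a unique fixed point $p$ in $\overline B$, and $f^{n'}$ has a unique fixed point $q$ in $\overline{B'}$;
\item $p\in B$ and $q\in B'$ are hyperbolic, and $\dim W^u(p)+\dim W^s(q)\ge d$.
\end{itemize}
This set is open. Let $\mathcal A'\subset\mathcal A$ be the open subset on which $W^u(\cO_p)$ and $W^s(\cO_q)$ have a transverse intersection in $U$. The strong leaves of $p$ and $q$ lie in their invariant manifolds. So Theorem~\ref{thm.connecting}, applied to $U\setminus(\cO_p\cup\cO_q)$, and Lemma~\ref{l.derivative} show that $\mathcal A'$ is dense in $\mathcal A$. Hence $\mathcal A\setminus\mathcal A'$ is nowhere dense. The complement of these countably many sets is the required residual set.
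\end{proof}

\begin{Remark}
In the volume-preserving case with $d\ge3$, all periodic points of a generic diffeomorphism are hyperbolic \cite{R}, and they exist by Theorem~\ref{thm.measures}. So $M$ is then a homoclinic class.
\end{Remark}

Fix a bounded distance $\ud$ on probability measures which is induced by a norm and defines the weak$*$-topology. Write $e^g_n(x)=\frac1n\sum_{j=0}^{n-1}\delta_{g^jx}$. The compact set $\mathcal M(g)$ of $g$-invariant probabilities varies upper semi-continuously with $g$. Its continuity points therefore form a residual subset of $\PH^r$.

\begin{Lemma}\label{l.segments}
Let $f$ be a continuity point of $\mathcal M$, let $\nu$ be ergodic for $f$, and let $\xi>0$. For every $g$ close to $f$ and every $n$ larger than a constant independent of $g$, there is $x\in M$ with $\ud(e^g_n(x),\nu)<\xi$.
\end{Lemma}

\begin{proof}
By the ergodic theorem, there is $n'$ with $\int\ud(e^f_{n'}(x),\nu)\,d\nu(x)<\xi/2$. Every $g$ close to $f$ has an invariant measure $\nu_g$ close to $\nu$, and so $\int\ud(e^g_{n'}(x),\nu)\,d\nu_g(x)<\xi/2$. The measure $e^g_n(x)$ is within $Cn'/n$ of the average of the measures $e^g_{n'}(g^jx)$, $0\le j<n$. By convexity and the invariance of $\nu_g$,
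\[\int\ud(e^g_n(x),\nu)\,d\nu_g(x)<\xi/2+Cn'/n.\]
For large $n$ the right side is less than $\xi$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.measures}]
Fix a countable basis of open sets $\cW$ in the space of probability measures. Let $\mathcal A_\cW$ be the set of $g\in\PH^r$ having a non-degenerate periodic orbit whose measure lies in $\cW$. It is open, so its boundary is nowhere dense. Let $f$ be a continuity point of $\mathcal M$ that lies on none of these boundaries. Such maps form a residual set.

Let $\mu$ be $f$-invariant and let $\cW$ contain $\mu$. It suffices to prove that $f$ is in the closure of $\mathcal A_\cW$, for then $f\in\mathcal A_\cW$. By the ergodic decomposition, there are ergodic measures $\nu_1,\dots,\nu_N$, not necessarily distinct, and $\xi>0$, such that the ball of radius $2\xi$ around $\frac1N\sum_i\nu_i$ lies in $\cW$.

Apply Theorem~\ref{thm.key} with a small neighborhood $\cV$ of $f$, with $P=\emptyset$, and with $\beta$ small. We obtain $g$ and $n>1/\beta$. By Lemma~\ref{l.segments}, there are points $x_i$ with $\ud(e^g_n(x_i),\nu_i)<\xi$. Item 1 of Theorem~\ref{thm.key} gives $\tilde g\in\cV$ with a periodic orbit. Its measure is within $\xi$ of $\frac1N\sum_ie^g_n(x_i)$, provided $\beta$ was chosen small enough in terms of $\xi$. So this measure lies in $\cW$. By Lemma~\ref{l.derivative}, we can make the orbit non-degenerate. Thus $\cV$ meets $\mathcal A_\cW$.
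\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.poulsen}]
By Theorem~\ref{thm.measures}, the metrizable Choquet simplex $\mathcal M(f)$ has dense extreme points. It is not a single point, since it contains both $m$ and periodic measures. By \cite{LOS}, it is the Poulsen simplex, and its set of extreme points is path connected. The ergodic measures form a $G_\delta$ set, which is dense. The measures of full support also form a $G_\delta$ set. It is dense because it contains $(1-t)\mu+tm$ for every $\mu\in\mathcal M(f)$ and $t\in(0,1]$.
\end{proof}

\end{document}
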